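\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\MT}{\textsc{MaxToll}}
\newcommand{\TR}{\textsc{TwoRows}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}

\title{Stackelberg network pricing with subsidies:\\
the approximation threshold of planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a leader who sets tolls, positive or negative, on $m$ arcs of a network and collects them from one user travelling on a shortest path. Roch, Marcotte and Savard approximate the optimal revenue within $\frac12\log_2 m+1$. We first prove that the ratio $(\frac12-\varepsilon)\log_2 m$ is NP-hard to achieve, even on planar networks. We then rule out every constant ratio on planar networks that are acyclic or undirected, even if subsidies are limited to a small fraction of the fixed costs. Finally we classify all minor-closed families of networks: either there is a fully polynomial approximation scheme, or the threshold is $\frac12\log_2 m$.
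\end{abstract}

\section{Introduction}

This paper deals with the pricing of networks that, like road maps, can be drawn in the plane. Our aim is to find out whether such structure helps a firm compute profitable tolls. We show that, if the firm may subsidize some arcs, planarity does not help at all: the guarantee known for arbitrary networks is already the best possible, leading constant included.

The toll problem (\MT) was formulated as a bilevel program by Labb\'e, Marcotte and Savard~\cite{LMS}. A leader prices $m$ arcs, and a follower replies with a shortest path. The same authors observed that an optimal solution may involve negative tolls~\cite{LMS2}. Cristi and Schr\"oder~\cite{CS} showed that such subsidies can multiply the revenue by a logarithmic factor, and that they are useless on series-parallel networks with one follower.

Roch, Marcotte and Savard~\cite{RMS} proved that \MT{} is strongly NP-hard and gave an algorithm with ratio $\frac12\log_2m+1$. Both results hold with or without sign constraints on the tolls. They asked whether this ratio can be improved. Briest, Hoefer and Krysta~\cite{BHK} later obtained a logarithmic ratio with a single price. On the negative side, Joret~\cite{Joret} proved APX-hardness, and Briest et al.~\cite{BCKLN} ruled out the ratio $2-\varepsilon$. These lower bounds, the strongest we know of in the literature, concern nonnegative tolls and arbitrary networks. Briest and Khanna~\cite{BK} asked for superconstant lower bounds, and for classes of graphs on which a constant ratio is possible.

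In this paper, tolls are unrestricted in sign, and we prove three results.
\begin{itemize}
\item On planar networks, the ratio $(\frac12-\varepsilon)\log_2m$ is NP-hard to achieve. Under the Exponential Time Hypothesis (ETH), the algorithm of~\cite{RMS} is optimal up to an \emph{additive} $O(\log\log m)$ (Theorem~\ref{thm:main}).
\item On planar acyclic networks, and on planar undirected networks with small subsidies, every constant ratio is NP-hard to achieve. Under ETH the ratio must be $\Omega(\log m/\log\log m)$ (Theorem~\ref{thm:acyclic} and Corollary~\ref{cor:undirected}).
\item A minor-closed class of networks admits a fully polynomial approximation scheme if it excludes some planar graph. Otherwise its threshold is $\frac12\log_2m$ (Corollary~\ref{cor:dichotomy}).
\end{itemize}
The reductions start from an exact NP-hard problem and do not use the PCP theorem. They do rely on subsidies, and they leave open the planar case with nonnegative tolls.

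Section~\ref{sec:model} presents the model and the problem from which we reduce. Section~\ref{sec:construction} builds the planar gadget on which both lower bounds rest. The three results are proved in Section~\ref{sec:analysis}.

\section{The model and an auxiliary problem}\label{sec:model}

\subsection{The model}

Let $G=(V,A)$ be a directed multigraph with origin $s$, destination $t$ and nonnegative integer \emph{fixed costs} $c(e)$. Among the arcs, $m$ are \emph{toll arcs} and the others are \emph{toll-free}. We assume that some $s$--$t$ path is toll-free. The leader puts a real toll $T(e)$ on each toll arc. The \emph{length} of $e$ is then $c(e)+T(e)$, where $T(e)=0$ on toll-free arcs. Sums along a path $P$ are written $c(P)$ and $T(P)$.

As in the bilevel formulation of~\cite{LMS,RMS}, the follower solves a linear program, that of sending one unit of flow from $s$ to $t$ at minimum total length. This program has an optimum exactly when no cycle has negative length; otherwise the follower could collect subsidies forever. We obtain the problem of Figure~\ref{fig:maxtoll}, in which ties are broken by the leader.

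\begin{figure}[h]
\centering
\fbox{\begin{tabular}{lp{10.5cm}}
\textbf{INSTANCE}: & a network $(G,c,s,t)$ with $m$ toll arcs\\[2pt]
\textbf{SOLUTION}: & a toll vector $T$ that creates no negative cycle, and a simple $s$--$t$ path $P$ that is shortest for $c+T$\\[2pt]
\textbf{MEASURE}: & the revenue $T(P)$, to be maximized
\end{tabular}}
\caption{\MT{} with unrestricted tolls}\label{fig:maxtoll}
\end{figure}

Let $OPT$ be the optimal revenue, and $OPT^+$ the optimal revenue under the constraint $T\ge0$. An algorithm \emph{has ratio} $f(m)$ if it earns at least $OPT/f(m)$ whenever $m$ is large enough. Let $\LL_\infty$ be the least cost of a toll-free $s$--$t$ path, $\LL_0$ the least fixed cost of any $s$--$t$ path, and $LP=\LL_\infty-\LL_0$. A feasible pair satisfies $c(P)+T(P)\le\LL_\infty$, so $OPT^+\le OPT\le LP$.

\begin{theorem}[Roch, Marcotte and Savard~\cite{RMS}]\label{thm:rms}
A feasible pair with $T\ge0$ and revenue at least $LP/(\frac12\log_2m+1)$ can be computed in polynomial time.
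\end{theorem}

\subsection{NP-hardness of an interval selection problem}

Our reductions start from the problem of Figure~\ref{fig:tworows}. Intervals from different partitions count as different objects, even when they are equal as sets.

\begin{figure}[h]
\centering
\fbox{\begin{tabular}{lp{10.5cm}}
\textbf{INSTANCE}: & two partitions $\II^+$ and $\II^-$ of $\{1,\dots,n\}$ into intervals, and a division of all these intervals into nonempty groups $1,\dots,r$, such that in each partition the group number is nondecreasing from left to right\\[2pt]
\textbf{QUESTION}: & can one select an interval from each group so that the selected intervals are pairwise disjoint?
\end{tabular}}
\caption{\TR}\label{fig:tworows}
\end{figure}

The proof below lists the parts of a planar formula in a sweeping order. A closely related statement is due to Pilz~\cite{Pilz}, who showed that planar 3-SAT remains hard when a cycle through all variables and then all clauses can be added to the drawing.

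\begin{lemma}\label{lem:tworows}
\TR{} is NP-hard.
\end{lemma}

\pf De Berg and Khosravi~\cite{dBK} proved that 3-SAT is NP-hard for formulas given with a drawing of the following kind. Variables are disjoint segments of the horizontal axis. Each clause is a horizontal segment. It lies above the axis and has only positive literals, or lies below and has only negative literals. A vertical \emph{leg} joins a clause to each of its variables, and there are no other intersections. We may assume that every variable occurs with both signs, by repeatedly deleting the other variables together with their clauses.

Draw a horizontal line between any two consecutive heights of horizontal segments. Number the points where these lines meet the legs by $1,\dots,n$, line by line from the top, and from left to right on each line. Cutting at these points breaks the drawing into \emph{pieces}. A piece is a portion of a leg, or else a clause or a variable with the stubs of its legs. The horizontal segments in one strip all have the same height, so the pieces of a strip have disjoint projections on the axis. Number the pieces by $1,\dots,r$, strip by strip from the top, and from left to right.

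Piece $j$ defines group $j$:
\begin{itemize}
\item a positive clause puts each of its lower ends into $\II^+$ as a singleton;
\item a negative clause puts each of its upper ends into $\II^-$ as a singleton;
\item any other piece puts the set of its lower ends into $\II^+$ and the set of its upper ends into $\II^-$.
\end{itemize}
Each point is a lower end of one piece and an upper end of one piece. In view of the two numberings, this is an instance of \TR.

Suppose that the formula has a satisfying assignment. Give each point the value of the variable of its leg. Every group then contains an interval of $\II^+$ made of true points or an interval of $\II^-$ made of false points. Such intervals are pairwise disjoint.

Conversely, given a disjoint selection, make a variable true if its piece selects its lower ends. A positive clause selects a point on one of its legs. The piece below that point cannot select its upper ends, so it selects its lower ends. This propagates down the leg to the variable, which is therefore true. Symmetrically, every negative clause contains a false variable.\qed

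ETH~\cite{IP} implies that 3-SAT on $\nu$ variables cannot be solved in time $2^{o(\nu)}$. The reductions above are polynomial and $r\le2n$. Hence, under ETH, there is a constant $\gamma>0$ such that
\begin{equation}\label{eq:eth}
\text{\TR{} cannot be solved in time }2^{O(n^\gamma)}.
\end{equation}

\section{The construction}\label{sec:construction}

\subsection{Preliminaries: tolls and potentials}

We use the standard dual description of shortest paths. For a \emph{potential} $\pi:V\to\mathbb R$ and an arc $e=(u,v)$, let $\Delta\pi(e)=\pi(v)-\pi(u)$.

\begin{definition}
A \textbf{consistent pair} $(P,\pi)$ is a simple $s$--$t$ path and a potential such that $\Delta\pi(e)\le c(e)$ on every toll-free arc, with equality on the toll-free arcs of $P$. Its \textbf{rise} is $\pi(t)-\pi(s)$, its \textbf{cost} is $c(P)$, and its \textbf{revenue} is its rise minus its cost.
\end{definition}

\begin{lemma}\label{lem:potential}
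The revenues that feasible tolls achieve on a path $P$ are exactly the revenues of the consistent pairs $(P,\pi)$.
\end{lemma}

Before the proof, we give an example. Take four vertices $s,a,b,t$ and toll arcs $(s,a)$, $(a,b)$, $(b,t)$ of cost 0. Add toll-free arcs $(s,a)$, $(b,t)$ of cost 2 and $(s,b)$, $(a,t)$ of cost 1. The potential $(0,2,1,3)$ is consistent with the path of toll arcs. It corresponds to the tolls $2,-1,2$ and earns 3. If the potential were not allowed to fall from $a$ to $b$, we would have
\begin{equation}\label{eq:bridge}
\pi(t)\le\pi(a)+1\le\pi(b)+1\le\pi(s)+2.
\end{equation}

\pf Let $(T,P)$ be feasible. By linear programming duality, some potential satisfies $\Delta\pi\le c+T$ on all arcs, with equality on $P$. Then $(P,\pi)$ is consistent and has revenue $T(P)$.

Conversely, given a consistent pair, set $T(e)=\Delta\pi(e)-c(e)$ on every toll arc. Each arc now has length at least $\Delta\pi(e)$, with equality on $P$. So no cycle is negative, $P$ is shortest, and $T(P)=\pi(t)-\pi(s)-c(P)$.\qed

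We shall build networks by substitution.

\begin{definition}
A \textbf{block} is a network in which no arc enters the origin and no arc leaves the destination; it need not contain a toll-free path. It is \textbf{planar} if it can be drawn in the plane with both terminals on one face. It \textbf{attains} $h$ if it has a consistent pair of cost $0$ with $\pi(s)=0$, $\pi(t)=h$ and $0\le\pi\le h$.
\end{definition}

Replacing an arc by a copy of a planar block preserves planarity, and the same holds for acyclicity. A simple $s$--$t$ path of the resulting network either uses no arc of the copy, or \emph{crosses} it once from origin to destination. In the second case, a consistent pair restricts to a consistent pair of the copy. We may thus speak of the rise, the cost and the revenue in a crossed copy.

\subsection{High-level description of the reductions}

Fix an instance of \TR. A toll-free arc of cost 0 prevents the potential from rising along it. If the path uses the arc, it also prevents the potential from falling. The leader's choices of route therefore act as switches. We arrange these switches in a planar \emph{frame} with two ends. The potential at one end can be far above the potential at the other if and only if the instance is a yes-instance.

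The first reduction turns the frame into a \emph{valve}, a block across which the potential can fall only in the yes case. The valve replaces the arc $(a,b)$ of the example, and the example is then substituted into itself. The second reduction, which may not use cycles, turns the frame into a \emph{filter}, across which the potential has to rise.

\subsection{The frame}

The frame has the following vertices, where $\sigma$ ranges over $\{+,-\}$:
\begin{itemize}
\item $u_0,\dots,u_n$, and $p_i^\sigma$ for $1\le i\le n$;
\item $w_0,\dots,w_r$, and $q_I$ for every interval $I$;
\item $z_j^\sigma$, whenever group $j$ contains an interval of $\II^\sigma$.
\end{itemize}
Its arcs are listed in Figure~\ref{fig:frame}. All toll arcs have fixed cost 0. The costs and roles of the last four types will be set separately in each reduction.

\begin{figure}[h]
\centering
\fbox{\begin{tabular}{lp{10.5cm}}
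toll arcs & $u_i\to p_i^\sigma$; and the path $q_{I_1}\to\dots\to q_{I_l}\to z_j^\sigma$, where $I_1<\dots<I_l$ are the intervals of $\II^\sigma$ in group $j$\\[3pt]
point switches & $p_i^\sigma\to u_{i-1}$ (toll-free, cost 0)\\[3pt]
group switches & $w_{j-1}\to q_I$ for $I$ in group $j$ (toll-free, cost 0)\\[3pt]
wires & $p_i^\sigma\to q_I$ for $i\in I\in\II^\sigma$\\[3pt]
rails & $u_i\to u_{i-1}$ and $w_{j-1}\to w_j$\\[3pt]
ties & $u_i\to z_j^\sigma$, where $i$ is the largest point covered by the intervals of $\II^\sigma$ in group $j$\\[3pt]
slots & $u_0\to w_0$ and $z_j^\sigma\to w_j$
\end{tabular}}
\caption{Arcs of the frame}\label{fig:frame}
\end{figure}

\begin{lemma}\label{lem:planar}
The frame, with origin $u_n$ and destination $w_r$, is a planar acyclic block.
\end{lemma}

\pf Put $u_n,\dots,u_0,w_0,\dots,w_r$ on the horizontal axis from left to right. Draw the rails and the slot $u_0\to w_0$ along the axis. We draw the objects of sign $+$ above the axis; those of sign $-$ are drawn below it in the same way.

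Draw $u_i,p_i^+,u_{i-1}$ as a triangle on its rail. Draw $w_{j-1},q_{I_1},\dots,q_{I_l},z_j^+,w_j$, from left to right, as a convex polygon on its rail. The remaining group switches are diagonals of this polygon with the common end $w_{j-1}$, so they do not cross.

All these vertices lie on the upper boundary of the drawing. List the wires and ties in the order of their tails $p_1^+,u_1,p_2^+,u_2,\dots$. Along this list the tails move to the left. Since group numbers are nondecreasing, the heads move weakly to the right. Hence the wires and ties can be drawn as nested arches. The extreme vertices $u_n$ and $w_r$ stay on the outer face, and every arc points from left to right.\qed

Suppose that $S$ is a disjoint selection. For each point $i$, choose a sign $\sigma(i)$ such that the interval of $\II^{\sigma(i)}$ containing $i$ is not in $S$. Let $P_U$ be the path from $u_n$ to $u_0$ through the vertices $p_i^{\sigma(i)}$. Let $P_W$ be the path from $w_0$ to $w_r$ that takes, in each group, the switch of the selected interval, then toll arcs, then a slot. For $h\ge0$, define
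\[
\pi_h=\begin{cases}
h&\text{on every }w_j,\text{ on }q_I\text{ for }I\in S,\text{ and on }p_i^\sigma\text{ for }\sigma\ne\sigma(i),\\
0&\text{on all other vertices.}
\end{cases}
\]

\begin{lemma}\label{lem:frame}
\textup{(i)} In the yes case, $\Delta\pi_h\le0$ on all switches and wires. Moreover $\Delta\pi_h=0$ on rails, on ties and on the switches of $P_U$ and $P_W$, and every slot leads from potential $0$ to potential $h$.

\textup{(ii)} In the no case, consider any set of arcs that contains a switch for each point and a switch for each group. It contains two switches $p_i^\sigma\to u_{i-1}$ and $w_{j-1}\to q_I$ such that $p_i^\sigma\to q_I$ is a wire.
\end{lemma}

\pf (i) Only the wires require an argument. If $p_i^\sigma\to q_I$ is a wire and $I\in S$, then $\sigma\ne\sigma(i)$, so both ends have potential $h$. If $I\notin S$, the head has potential 0.

(ii) The group switches select an interval from each group. Two of these intervals share a point $i$, and necessarily one is in $\II^+$ and the other in $\II^-$. Whichever switch of $i$ belongs to the set, its tail is wired to one of the two.\qed

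\subsection{The valve}

The \emph{valve} is obtained from the frame as follows.
\begin{enumerate}
\item Delete the ties and the slot $u_0\to w_0$. Make the other slots toll arcs.
\item Reverse the rails. Make the rails and the wires toll-free.
\item Add a toll arc $w_r\to u_n$.
\item Add an origin $a$, a destination $b$, and toll-free arcs $a\to w_0$ and $u_0\to b$.
\end{enumerate}
All fixed costs are 0. The valve is a block with at most $6n+1$ toll arcs. It is planar: the arc $w_r\to u_n$ fits in the outer face by Lemma~\ref{lem:planar}, and $a$ and $b$ can be placed along the deleted slot.

\begin{lemma}\label{lem:valve}
In the yes case, for every $h\ge0$, the valve has a consistent pair with $\pi(a)=h$, $\pi(b)=0$ and $0\le\pi\le h$. In the no case, every consistent pair has $\pi(a)\le\pi(b)$.
\end{lemma}

\pf In the yes case, take the path $a,P_W,P_U,b$, extend $\pi_h$ to $a$ and $b$, and apply Lemma~\ref{lem:frame}(i).

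In the no case, let $(P,\pi)$ be consistent. Let $U$ consist of $b$ and all vertices $u_i$ and $p_i^\sigma$. The only arc that enters $U$ is $w_r\to u_n$. As $P$ is simple, it goes from $a$ to $w_r$ outside $U$, and then from $u_n$ to $b$ inside $U$.

Consider the set formed by $a,w_0,\dots,w_{j-1}$ and the vertices $q$ and $z$ of the groups before $j$. The only arcs that leave it are the switches of group $j$, so $P$ uses one of them. Similarly, inside $U$, only the switches of point $i$ leave the set of vertices of index at least $i$, so $P$ uses one of those.

Take the two switches of $P$ given by Lemma~\ref{lem:frame}(ii). Then
\[
\pi(a)=\pi(w_0)\le\pi(w_{j-1})=\pi(q_I)\le\pi(p_i^\sigma)=\pi(u_{i-1})\le\pi(u_0)=\pi(b).
\]
The equalities come from toll-free arcs of $P$. The middle inequality comes from the wire, and the other two from the reversed rails.\qed

\subsection{A detailed example}

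Let $n=1$, and write $q^+$ and $q^-$ for the vertices of the two intervals. If both intervals are in group 1, the answer is yes. The path
\[
a,\ w_0,\ q^+,\ z_1^+,\ w_1,\ u_1,\ p_1^-,\ u_0,\ b
\]
can carry the tolls $-h,\,h,\,-h,\,0$ on its four toll arcs, for a net subsidy of $h$.

If the intervals form groups 1 and 2, the answer is no. Every path begins with $a,w_0,q^+,z_1^+,w_1,q^-,z_2^-,w_2,u_1$. If it continues through $p_1^+$, the wire $p_1^+\to q^+$ closes a cycle that contains all its toll arcs. If it continues through $p_1^-$, its toll arcs are split between two cycles, closed by the rail $w_1\to w_0$ and by the wire $p_1^-\to q^-$. Either way, a net subsidy would create a negative cycle.

\section{Analysis}\label{sec:analysis}

\subsection{The threshold of planar networks}

\begin{theorem}\label{thm:main}
Consider \MT{} on planar networks with fixed costs in $\{0,1,2\}$.

\textup{(i)} For every $\varepsilon\in(0,\frac12)$, it is NP-hard to achieve the ratio $(\frac12-\varepsilon)\log_2m$.

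\textup{(ii)} Under ETH, there is a constant $C$ such that no polynomial time algorithm has ratio $\frac12\log_2m-C\log_2\log_2m$.
\end{theorem}

\pf Let $Z_0$ consist of two parallel arcs, a toll arc of cost 0 and a toll-free arc of cost 2. Build $Z_{k+1}$ on four vertices $s,a,b,t$ from
\begin{itemize}
\item a copy of $Z_k$ from $s$ to $a$, and another from $b$ to $t$;
\item a copy of the valve from $a$ to $b$;
\item toll-free arcs $(s,b)$ and $(a,t)$ of cost 1.
\end{itemize}
These are the networks used in~\cite{RMS} to exhibit the gap between $LP$ and $OPT$, with a valve in place of each central arc. Every $Z_k$ is a planar block. Its number of toll arcs satisfies
\begin{equation}\label{eq:size}
2^k\le m\le 2^k+(2^k-1)(6n+1)\le 8n\,2^k.
\end{equation}
A valve can be crossed at cost 0, but not by a toll-free path. Hence $\LL_0=0$ and $LP=\LL_\infty=k+2$.

In the yes case, we claim that $Z_k$ attains $k+2$. This is clear for $k=0$. In $Z_{k+1}$, use the pair of $Z_k$ in the first copy, and the same pair with potentials raised by 1 in the second. This gives
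\[
\pi(s)=0,\qquad\pi(a)=k+2,\qquad\pi(b)=1,\qquad\pi(t)=k+3.
\]
In the valve, use Lemma~\ref{lem:valve} with $h=k+1$ and raise the potentials by 1. Both arcs of cost 1 have $\Delta\pi=1$. So the concatenation of the three paths is consistent with $\pi$, and it has cost 0.

In the no case, we claim that every consistent pair of $Z_k$ has revenue at most 2. This is again clear for $k=0$. If a path of $Z_{k+1}$ crosses the valve from $a$ to $b$, then $\pi(a)\le\pi(b)$ by Lemma~\ref{lem:valve}, and (\ref{eq:bridge}) bounds the rise by 2. Any other path crosses one copy of $Z_k$ and uses one arc of cost 1. That arc adds 1 to both the rise and the cost. The revenue is therefore the revenue in the copy, which is at most 2 by induction.

By Lemma~\ref{lem:potential}, an algorithm with ratio smaller than $k/2+1$ on $Z_k$ earns more than 2 in the yes case, and only then. It thus decides \TR.

For (i), take $k=\lceil\varepsilon^{-1}\log_2(8n)\rceil$. The network has polynomial size. By (\ref{eq:size}), $\log_2m\le(1+\varepsilon)k$, so $(\frac12-\varepsilon)\log_2m\le k/2$.

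For (ii), take $k=\lceil n^\gamma\rceil$. The network has size $2^{O(n^\gamma)}$, and $n\le(\log_2m)^{1/\gamma}$. By (\ref{eq:size}),
\[
\frac k2+1\ \ge\ \frac12\log_2m-\frac1{2\gamma}\log_2\log_2m-\frac12.
\]
For $C=1/\gamma$ and large $n$, the ratio in the statement is smaller than this. Such an algorithm would contradict (\ref{eq:eth}).\qed

The same networks show that it is hard to tell whether subsidies are worth anything.

\begin{corollary}\label{cor:subsidy}
For every $\varepsilon\in(0,\frac12)$, it is NP-hard to distinguish planar networks with $OPT=OPT^+=2$ from planar networks with $OPT^+=2$ and $OPT=LP\ge2+(1-2\varepsilon)\log_2m$.
\end{corollary}

\pf It remains to check that $OPT^+=2$ in $Z_k$. With nonnegative tolls, the potential in the first half of the proof of Lemma~\ref{lem:potential} never falls along $P$. The argument for the no case then gives $OPT^+\le2$. Conversely, price the valves prohibitively and put a toll of 2 in every copy of $Z_0$. All remaining paths have length $k+2$, and some of them pay 2.\qed

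\subsection{Acyclic and undirected networks}

The valve draws its strength from the ban on negative cycles. We now show that a nearly logarithmic lower bound survives when there are no cycles at all.

\begin{theorem}\label{thm:acyclic}
On planar acyclic networks, \MT{} is NP-hard to approximate within any constant. Under ETH, there is a constant $c_0>0$ such that no polynomial time algorithm has ratio $c_0\log_2m/\log_2\log_2m$ on these networks.
\end{theorem}

The proof alternates two operations on blocks. Both preserve planarity, acyclicity and the existence of a toll-free path.

The \emph{filter} $F(X)$ is the frame with a copy of the block $X$ in every slot. Its wires, rails and ties are toll-free and have cost 1. Let $K=n+r+1$.

\begin{lemma}\label{lem:filter}
\textup{(i)} In the yes case, if $X$ attains $h$, then so does $F(X)$.

\textup{(ii)} Every consistent pair of $F(X)$ crosses a copy of $X$, and its rise is at most $K$ plus the rise in that copy. In particular, $OPT(F(X))\le OPT(X)+K$.

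\textup{(iii)} In the no case, every consistent pair of $F(X)$ of cost $0$ has rise at most $K$.
\end{lemma}

\pf (i) Follow $P_U$, the slot $u_0\to w_0$ and $P_W$, with the potential $\pi_h$. Give every copy of $X$ the potential of the pair that attains $h$, and use its path in the crossed copies. Lemma~\ref{lem:frame}(i) shows that the result is consistent. Its cost is 0.

(ii) The set $\{w_0,\dots,w_r\}$ can be entered only through a slot. Rails and ties lead from $u_n$ to the tail of any slot at cost at most $n$. Rails lead from its head to $w_r$ at cost at most $r$.

(iii) A path of cost 0 avoids the wires, rails and ties, so it uses a switch for each point and for each group. With the switches of Lemma~\ref{lem:frame}(ii),
\[
\pi(w_r)\le\pi(w_{j-1})+r=\pi(q_I)+r\le\pi(p_i^\sigma)+r+1=\pi(u_{i-1})+r+1\le\pi(u_n)+K.
\]
\qed

The leader may escape (iii) by paying a single unit. The second operation makes this expensive. For an integer $D\ge2$, the \emph{amplifier} $M(Y)$ consists of copies $Y_1,\dots,Y_D$ of a block $Y$, with terminals $s_i$ and $t_i$. Its own terminals are $s=s_1$ and $t=t_D$. We add
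\begin{itemize}
\item toll arcs $(t_i,s_{i+1})$ of cost 0, for $i<D$;
\item toll-free \emph{entries} $(s,s_i)$ for $i>1$ and \emph{exits} $(t_i,t)$ for $i<D$, all of cost $D$.
\end{itemize}
To draw it in the plane, put the copies in a row, the entries above and the exits below.

\begin{lemma}\label{lem:amplifier}
\textup{(i)} If $Y$ attains $h$, then $M(Y)$ attains $h+D$.

A consistent pair of $M(Y)$ crosses consecutive copies $Y_i,\dots,Y_l$, with $i\le l$, and has the following properties.

\textup{(ii)} Its rise is at most $2D$ plus the rise in any crossed copy.

\textup{(iii)} If its cost is less than $D$, then it crosses some copy at cost $0$.

\textup{(iv)} If $i=l$, or if its cost in $Y_l$ is at least $D$, then its revenue is at most $OPT(Y)$.
\end{lemma}

\pf (i) Cross all copies. Use the pair that attains $h$ in each of them, with potentials raised by $D$ in all but the first. Then $\Delta\pi\le D$ on entries and exits.

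(ii) For every copy $Y_j$, we have $\pi(s_j)\le\pi(s)+D$ and $\pi(t)\le\pi(t_j)+D$.

(iii) The path uses no entry and no exit, so it crosses all $D$ copies. Its costs in these copies are nonnegative integers with sum less than $D$.

(iv) An entry or exit on the path adds $D$ to both the rise and the cost. If $i=l$, the revenue is therefore the revenue in $Y_i$. If $i<l$, the part of the path after $t_i$ adds at most $D$ to the rise, because of the exit $(t_i,t)$. By assumption it adds at least $D$ to the cost.\qed

\noindent\emph{Proof of Theorem~\ref{thm:acyclic}:} Fix an integer $J\ge1$ and let $D=(J+1)K$. Let $X_0$ be a single toll-free arc of cost 0, and let $X_{k+1}=M(F(X_k))$. In the yes case, parts (i) of the two lemmas show that $X_J$ attains $JD$.

Now assume the no case. A consistent pair of $X_k$ of cost less than $D$ has rise at most $K+2D$. This is clear for $k=0$. For $k\ge1$, the pair crosses a filter at cost 0 by Lemma~\ref{lem:amplifier}(iii), and Lemmas~\ref{lem:filter}(iii) and~\ref{lem:amplifier}(ii) give the bound. By Lemma~\ref{lem:filter}(ii), it follows that
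\begin{equation}\label{eq:cheap}
\text{a consistent pair of $F(X_k)$ of cost less than $D$ has rise at most $2K+2D$.}
\end{equation}

Take any consistent pair of $X_{k+1}$, and consider the last copy of $F(X_k)$ that it crosses. If the cost there is at least $D$, the revenue is at most $OPT(X_k)+K$, by Lemmas~\ref{lem:amplifier}(iv) and~\ref{lem:filter}(ii). Otherwise the rise is at most $2K+4D$, by (\ref{eq:cheap}) and Lemma~\ref{lem:amplifier}(ii). Thus
\[
OPT(X_{k+1})\le\max\{OPT(X_k)+K,\ 2K+4D\}.
\]
By induction, $OPT(X_J)\le4D+(J+1)K=5D$. Hence an algorithm with ratio smaller than $J/5$ on $X_J$ decides \TR.

The frame has at most $11K$ arcs, and the amplifier multiplies the number of arcs by at most $4D$. So $X_J$ has at most $(44KD)^J$ arcs. For constant $J$ this is polynomial, which proves the first claim.

For the second, take $J=\lceil n^{\gamma/2}\rceil$. The network has size $2^{O(n^\gamma)}$, and $J\le\log_2m\le C_1J\log_2J$ for a constant $C_1\ge1$ and all large $n$. Therefore $\log_2m/\log_2\log_2m\le C_1J$. Any $c_0<1/(5C_1)$ would contradict (\ref{eq:eth}).\qed

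In an \emph{undirected} network, each edge can be travelled both ways, with the same length $c+T$.

\begin{corollary}\label{cor:undirected}
Fix a rational $\theta\in(0,1]$. Theorem~\ref{thm:acyclic} also holds for planar undirected networks in which tolls must satisfy $T(e)\ge-\theta\,c(e)$.
\end{corollary}

\pf Let $\nu:V\to\{1,\dots,|V|\}$ be a topological numbering of $X_J$, and let $\Lambda=\lceil\LL_\infty/\theta\rceil$. Add $\Lambda\,\Delta\nu(e)$ to the fixed cost of each arc $e$, and forget the orientations.

Every $s$--$t$ path of $X_J$ becomes more costly by the same amount $B=\Lambda(\nu(t)-\nu(s))$. A path that uses an edge backwards has fixed cost at least $B+2\Lambda$. This exceeds the toll-free distance $B+\LL_\infty$, so such a path earns nothing. Every solution with positive revenue is therefore a solution in $X_J$, and the bound $5D$ remains valid in the no case.

In the yes case, let $(P,\pi)$ attain $JD$, and note that $JD\le\LL_\infty$. The tolls $T=\Delta\pi$ of Lemma~\ref{lem:potential} are at least $-JD\ge-\theta\Lambda$, so they respect the limit. Let $\pi'=\pi+\Lambda\nu$. On every arc of $X_J$, the new length is at least $\Delta\pi'$, with equality on $P$, and $\Delta\pi'\ge\Lambda-JD\ge0$. So every edge has length at least $|\Delta\pi'|$, and $P$ is still shortest.\qed

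\subsection{Minor-closed classes}

It remains to show that planar networks are the only obstruction. The next result combines dynamic programming with a proportional discount that absorbs rounding errors. The discount is a known device in pricing, usually credited to Nisan (see~\cite{CHK}).

\begin{theorem}\label{thm:treewidth}
\MT{} has a fully polynomial approximation scheme on networks whose underlying undirected graph has bounded treewidth.
\end{theorem}

\pf Delete the vertices that cannot be reached from $s$; toll arcs leaving them will get toll 0. Replace $c$ by $c-\Delta\delta$, where $\delta$ is the distance from $s$ for the fixed costs. Costs stay nonnegative, cycles keep their lengths, and all $s$--$t$ paths change by the same amount. Now $\LL_0=0$ and $\LL_\infty=LP$, which we may assume positive. For $\varepsilon\in(0,\frac12)$, let
\[
N=|V|,\qquad\eta=\frac{\varepsilon^2LP}{4N^2m}.
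\]
Theorem~\ref{thm:rms} gives $OPT\ge LP/m$, so $4N^2\eta/\varepsilon\le\varepsilon\,OPT$.

We first bound the potentials. Let $(P,\pi)$ be an optimal consistent pair with $\pi(s)=0$. Then $0\le c(P)\le\pi(t)\le LP$. Let $E$ be the union of $[0,\pi(t)]$ and of the intervals $[\pi(u),\pi(v)]$ over the toll-free arcs $(u,v)$ of $P$. Its measure is at most $2LP$. The map $x\mapsto\int_0^x\mathbf 1_E$ is nondecreasing, never increases distances, and preserves the lengths of these intervals. Composing $\pi$ with it keeps the pair consistent and optimal. We may thus assume $|\pi|\le2LP$.

Call $(\hat P,\hat\pi)$ a \emph{rounded pair} if $\hat P$ is a simple $s$--$t$ path, $\hat\pi$ takes values in $\eta\mathbb Z\cap[-2LP-\eta,\,2LP]$, and
\[
\Delta\hat\pi\le c+\eta\ \text{ on toll-free arcs},\qquad
\Delta\hat\pi\ge c-\eta\ \text{ on toll-free arcs of }\hat P.
\]
Its value is $H-c(\hat P)$, where $H=\hat\pi(t)-\hat\pi(s)$. Rounding $\pi$ down gives a rounded pair of value at least $OPT-\eta$.

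We compute a rounded pair of maximum value. We may let $\hat P$ be any $0$--$1$ flow of value 1, since removing its cycles only drops constraints and costs. Process the arcs along a tree decomposition of width $w$, found as in~\cite{Bodlaender}. A state records, for each vertex of the current bag, its potential and its net outflow on the arcs already processed. The constraints of an arc are checked when it is processed, and flow conservation is checked when a vertex is forgotten. There are $(|A|/\varepsilon)^{O(w)}$ states per bag.

From the best rounded pair, define $T(e)=(1-\varepsilon)(\Delta\hat\pi(e)-c(e))+N\eta$ on toll arcs. The length of any arc can then be written
\[
(1-\varepsilon)\Delta\hat\pi(e)+\varepsilon c(e)+\xi(e).
\]
Here $\xi=N\eta$ on toll arcs, $\xi\ge-\eta$ on toll-free arcs, and $\xi\le\eta$ on the toll-free arcs of $\hat P$. A simple cycle through a toll arc has $\sum\xi\ge0$, so no cycle is negative. Let $Q$ be a shortest simple $s$--$t$ path. Comparing it with $\hat P$ gives
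\[
(1-\varepsilon)H+\varepsilon c(Q)-N\eta\ \le\ c(Q)+T(Q)\ \le\ (1-\varepsilon)H+\varepsilon c(\hat P)+N^2\eta.
\]
Hence $c(Q)\le c(\hat P)+2N^2\eta/\varepsilon$, and
\[
T(Q)\ge(1-\varepsilon)(H-c(Q))-N\eta\ge(1-\varepsilon)OPT-\frac{4N^2\eta}{\varepsilon}\ge(1-2\varepsilon)OPT.
\]
\qed

\begin{corollary}\label{cor:dichotomy}
Let $\mathcal C$ be a minor-closed class of graphs, and restrict \MT{} to networks whose underlying simple graph is in $\mathcal C$. If $\mathcal C$ excludes some planar graph, there is a fully polynomial approximation scheme. Otherwise the ratio $\frac12\log_2m+1$ is achievable in polynomial time, and the ratio $(\frac12-\varepsilon)\log_2m$ is NP-hard to achieve for every $\varepsilon\in(0,\frac12)$.
\end{corollary}

\pf Graphs that exclude a fixed planar minor have bounded treewidth~\cite{RS}. The first case thus follows from Theorem~\ref{thm:treewidth}, and the second from Theorems~\ref{thm:rms} and~\ref{thm:main}.\qed

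\section{Concluding remarks}

Roch, Marcotte and Savard noted that a better algorithm would need an upper bound sharper than $LP$. For unrestricted tolls, Corollary~\ref{cor:subsidy} shows that no efficiently computable bound has an asymptotically smaller worst-case gap, even in the plane, unless P${}={}$NP. Their algorithm never offers a subsidy. Subsidies can multiply the revenue by almost $\frac12\log_2m$, yet in the worst case an efficient leader cannot capture this gain.

For planar acyclic networks, a factor $\log\log m$ separates Theorem~\ref{thm:acyclic} from the upper bound. It comes from the polynomial number of copies used at each level of the recursion, and we do not know whether it can be removed.

Finally, both reductions need the potential to fall along the optimal path, which nonnegative tolls forbid. Does \MT{} with $T\ge0$ admit a constant ratio, or even an approximation scheme, on planar networks?

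\end{document}
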